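\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\gt}{{\widetilde g}}
\newcommand{\gb}{{\overline g}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\dH}{\dot{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\err}{\operatorname{err}}
\newcommand{\tn}{{\mathrm{tan}}}
\newcommand{\jb}[1]{\langle #1\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
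\numberwithin{equation}{section}

\title{Exact Ambient Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

The conformal sphere is the space of rays in the light cone of Minkowski
space. Fefferman and Graham \cite{FG} showed that a general conformal
manifold of dimension $n$ and signature $(p,q)$ has a similar description.
Minkowski space is replaced by a homogeneous metric of signature
$(p+1,q+1)$, the ambient metric, which is required to be Ricci-flat. Their
existence theorem is formal. The Ricci tensor vanishes along the cone, to
infinite order if $n$ is odd and to a finite order if $n$ is even, but it
need not vanish on any open set. This is enough for invariant theory, and the
problem of solving the equations exactly is set aside in \cite{FG}.

In this paper we solve that problem locally, with no hypothesis other than
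smoothness. We show that near every point of every smooth conformal manifold,
of any dimension and signature, there is an ambient metric which is exactly
Ricci-flat on both sides of the cone (Theorem~\ref{main}). Equivalently, every
smooth conformal structure is locally the conformal infinity of an Einstein
metric (Theorem~\ref{poincare}). The solution is smooth away from the cone,
and on the cone it has the singularity at order $n/2$ which the formal theory
allows. This singularity cannot be removed. For $n$ even the obstruction
tensor forces it in general. For $n$ odd and definite signature we show that
a smooth straight exact solution exists only when the conformal structure is
real-analytic (Theorem~\ref{sharp}).

Exact solutions were known in the following cases. For real-analytic data
the formal series converge; see \cite{FG}, \cite{K}, \cite{R}. For smooth
data the nature of the equations depends on the signature and on the side of
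the cone. If the conformal structure is definite, one side is elliptic, and
there Gursky and Sz\'ekelyhidi \cite{GS} constructed a solution on a collar
of any closed manifold. The other side is hyperbolic. It was treated by
Friedrich \cite{Fr1} for $n=3$, by Anderson \cite{An2} for $n$ odd, and in
general by Rodnianski and Shlapentokh-Rothman \cite{RS} and Hintz \cite{Hi}.
If the conformal structure is Lorentzian, one side is an initial-boundary
value problem of anti-de Sitter type. For compatible initial data this was
solved by Friedrich \cite{Fr2} when $n=3$ and by Enciso and Kamran \cite{EK}
in general. On the other side of a Lorentzian structure, and on both sides
when $p,q\geq2$, the equations are ultrahyperbolic. We know of no earlier
existence theorem for general smooth data in these cases.

For an ultrahyperbolic equation the Cauchy problem is ill-posed and there is
no maximum principle. In particular the usual treatment of the gauge fails:
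a solution of the gauge-fixed equations need not be Einstein, because the
equation for the gauge error has no uniqueness theorem. We therefore solve
the linearized equations without fixing a gauge, by duality from an estimate
for test tensors modulo infinitesimal diffeomorphisms. Two gauges are used
together in this estimate. One separates the linearized operator into scalar
operators of Bessel type. The other is elliptic with respect to an auxiliary
Euclidean structure, and makes the error in the first gauge a term of lower
order.

Several ingredients come from elsewhere. The separating gauge is a curved
version of Metsaev's modified de Donder gauge on anti-de Sitter space
\cite{Me}. The multiplier argument is of the kind used by H\"ormander
\cite{Ho} and Morawetz \cite{Mw}. The iteration is that of Nash and Moser
\cite{Ms}. It has been applied to nonlinear equations of real principal type,
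without gauge freedom or a singular boundary, by Goodman and Yang \cite{GY}
and Nakamura and Maeda \cite{NM}; see also \cite{D}. Theorem~\ref{sharp}
rests on the use of the obstruction tensor as an elliptic system, which is
due to Anderson \cite{An1} and Helliwell \cite{He}.

Our theorem is local on the conformal manifold. We do not know whether an
exact solution exists over the whole of every compact manifold of indefinite
signature. The proof needs a function which is convex along null geodesics,
and there is none when a null geodesic is closed.

Section~\ref{exact} states the results. Section~\ref{iteration} reduces the
existence theorem to one step of an iteration, and Section~\ref{linear}
reduces that step to an estimate. Sections~\ref{gauge} and \ref{estimate}
prove the estimate. Throughout, smooth means $C^\infty$, and results of
\cite{FG} are numbered as in the arXiv version.

\section{Exact Ambient Metrics}\label{exact}

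Let $g$ be a smooth metric of signature $(p,q)$ on a manifold $M$ of dimension
$n$. A straight ambient metric in normal form relative to $g$ is written
\begin{equation}\label{ambient}
\gt=2\rho\,dt^2+2t\,dt\,d\rho+t^2g_\rho
\end{equation}
near $\{\rho=0\}$ in $\R_+\times M\times\R$, where $g_\rho$ is a family of
metrics on $M$ with $g_0=g$. In \cite{FG}, such a metric is called a
generalized ambient metric if it is $C^1$, is smooth for $\rho\neq0$, and has
Ricci tensor vanishing to infinite order at $\rho=0$. We call it {\it exact}
if $\Ric(\gt)=0$ for $\rho\neq0$. When $n=2$ every conformal structure is
locally flat and has a flat ambient metric. So we assume from now on that
$n\geq3$.

\begin{theorem}\label{main}
Let $g$ be a smooth metric of any signature on $M$ and let $x_0\in M$. Over
some neighborhood of $x_0$ there is an exact generalized ambient metric of the
form \eqref{ambient}. It is of class $C^k$ for every $k<n/2$. It differs from
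the formal ambient metric of \cite[Theorem 2.9]{FG} by $O(|\rho|^{n/2})$ if
$n$ is odd and by $O(|\rho|^{n/2}\log|\rho|)$ if $n$ is even.
\end{theorem}

We will deduce this from the corresponding statement for Poincar\'e metrics.

\begin{theorem}\label{poincare}
Let $g$ and $x_0$ be as above. There are a neighborhood $U$ of $x_0$ and a
smooth family $g_r$, $0<r<r_0$, of metrics on $U$ tending to $g$ as $r\to0$,
such that
$$
g_+=r^{-2}(dr^2+g_r)\quad\text{satisfies}\quad \Ric(g_+)=-ng_+.
$$
If $n$ is odd, $g_r$ is smooth up to $r=0$. If $n$ is even, it has an
expansion $\sum_{l\geq0}g_r^{[l]}(r^n\log r)^l$ with coefficients smooth and
even in $r$, which may be differentiated term by term. In both cases the
expansion is one of the formal solutions of \cite[Theorem 4.8]{FG}.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{main} using Theorem~\ref{poincare}]
Under the substitution $\rho=-r^2/2$, the metric \eqref{ambient} on
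$\{\rho<0\}$ is the cone over $g_+$, and it is Ricci-flat exactly when
$\Ric(g_+)=-ng_+$ (\cite[Propositions 4.6, 4.7]{FG}). This gives $\gt$ for
$\rho<0$. For $\rho>0$, apply Theorem~\ref{poincare} to $-g$, replace $\rho$
by $-\rho$, and change the sign of the resulting ambient metric. These
operations preserve Ricci-flatness and the form \eqref{ambient}. By
\cite[Theorem 2.9, Proposition 3.6]{FG}, on each side the terms of order less
than $n/2$ in $\rho$ are those of the formal ambient metric of $g$. The
remaining assertions follow from the expansions.
\end{proof}

The next result shows that Theorem~\ref{main} would be false if $\gt$ were
required to be smooth, even when the formal theory has no obstruction.

\begin{theorem}\label{sharp}
Let $n$ be odd and $g$ positive definite. There is a smooth straight
Ricci-flat ambient metric over a neighborhood of $x_0$ if and only if $[g]$
has a representative which is real-analytic in some chart about $x_0$.
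\end{theorem}

\begin{proof}
Sufficiency is the convergence of the formal series, discussed at the end of
\cite[Chapter 3]{FG}. Conversely, put a smooth solution in the form
\eqref{ambient} by \cite[Proposition 2.8]{FG}. Then $dr^2+g_{\rho}$, with
$\rho=-r^2/2$, is a smooth Riemannian metric near $(x_0,0)$ in the
even-dimensional manifold $M\times\R$. It is invariant under $r\mapsto-r$ and
conformally Einstein for $r\neq0$. Hence its obstruction tensor vanishes
(\cite[Theorem 3.8]{FG}). Solve the Dirichlet problem for the conformal
Laplacian, with boundary value $1$, on a small invariant ball. This gives an
invariant scalar-flat metric $\widehat g$ in the same conformal class.

By the formula for the obstruction tensor in \cite[Theorem 3.8]{FG},
$\Delta^{(n-1)/2}\Ric(\widehat g)$ is equal to terms of lower order. In
harmonic coordinates this is an analytic elliptic system for $\widehat g$, so
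$\widehat g$ is analytic \cite{Mo}. The hypersurface $\{r=0\}$ is the fixed
set of an isometry. It is therefore totally geodesic, hence analytic, and the
metric induced on it is an analytic representative of $[g]$.
\end{proof}

The condition fails, for example, if $g$ is flat on an open set whose closure
contains $x_0$ but is not conformally flat in any neighborhood of $x_0$.

\section{Iteration}\label{iteration}

We work on $\{r>0\}\times\R^n$ and write $'$ for $\pa_r$. Indices $i,j,k,l$
refer to $\R^n$ and are called tangential. Let $\eta$ be the standard diagonal
form of signature $(p,q)$, and set
$$
Q=(-1,1)^n,\qquad \Omega=(0,1)\times Q,\qquad \Pi=(0,2]\times[-2,2]^n .
$$
For a metric $\gb$, the tensor $E=\Ric(r^{-2}\gb)+nr^{-2}\gb$ is given by
\begin{equation}\label{E}
E=\Ric(\gb)+(n-1)r^{-1}\nabla^2r+r^{-1}(\Delta r)\gb+nr^{-2}(1-|dr|^2)\gb .
\end{equation}
From now on $g$ denotes a family of metrics on $\R^n$ depending on $r$, and
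$\gb=dr^2+g$. Then $E=E(g)$ has components
\begin{equation}\label{Enormal}
\begin{split}
2E_{ij}&=-g''_{ij}+g^{kl}g'_{ik}g'_{jl}-\tfrac12g^{kl}g'_{kl}g'_{ij}\\
&\qquad+r^{-1}\big((n-1)g'_{ij}+g^{kl}g'_{kl}g_{ij}\big)+2\Ric(g)_{ij},\\
2E_{ri}&=g^{kl}(\nabla_kg'_{il}-\nabla_ig'_{kl}),\\
2E_{rr}&=-g^{kl}g''_{kl}+\tfrac12g^{ij}g^{kl}g'_{ik}g'_{jl}+r^{-1}g^{kl}g'_{kl}.
\end{split}
\end{equation}
We write $E_\tn=(E_{ij})$. For $\widehat E=E-\frac12(\tr E)\gb$, the Bianchi
identity reads
\begin{equation}\label{bianchi}
\dv\widehat E=(n-1)r^{-1}\widehat E(\pa_r,\cdot)-r^{-1}(\tr\widehat E)\,dr .
\end{equation}

Let $H^j_b$ be the Sobolev spaces in $r$ defined by the derivative $r\pa_r$
and the measure $dr/r$. The functions may take values in a Sobolev space in
$x$, which we indicate in parentheses. Recall that $H^1_b\subset L^\infty$. Set
$$
\nu=\tfrac n2+1,\qquad\text{so that}\quad 2<\nu<n\quad\text{and}\quad
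r^{\nu-2}H^0_b=L^2(r^{1-n}dr).
$$
Let $\|\psi\|_{(t)}$ be the norm in $r^\nu H^3_b(H^t(\R^n))$. Let $\err(g)$ be
the norm of $E(g)|_\Omega$ in $r^{\nu-2}H^1_b(L^2(Q))$.

Let $\ga$ be a metric on $\R^n$ equal to $\eta$ outside $[-2,2]^n$. Let
$\sum_{2j<n}r^{2j}\ga^{(j)}$, with $\ga^{(0)}=\ga$, be the part of order less
than $n$ of its formal Poincar\'e metric. The $\ga^{(j)}$ are natural tensors
of $\ga$, and for $j\geq1$ they vanish where $\ga$ is flat. Fix a cutoff
function $\chi_0(r)$ equal to $1$ for $r\leq1$ and to $0$ for $r\geq2$, and
put
$$
g^\circ=\eta+\chi_0(r)\Big(\sum_{2j<n}r^{2j}\ga^{(j)}-\eta\Big).
$$
By \cite[Theorem 4.5]{FG}, $E(g^\circ)$ is smooth and $O(r^{n-2})$. In
particular it lies in $r^{\nu-2}H^1_b$.

The following definition involves a large integer $t_0$, a small $\ep>0$, and
a sequence of constants $K_t$.

\begin{definition}
The family $g=g^\circ+\psi$ is {\it admissible at frequency $\la$} if $\psi$
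is supported in $\Pi$, $\|\ga-\eta\|_{C^{t_0+n}}+\|\psi\|_{(t_0)}\leq\ep$, and
for all integers $t\geq1$,
$$
\|\ga-\eta\|_{C^{t_0+n+t}}\leq K_t,\qquad \|\psi\|_{(t_0+t)}\leq K_t\la^t .
$$
\end{definition}

For such $g$, the functions $g'/r$ and $g''$ are bounded and
$E(g)\in r^{\nu-2}H^1_b$. Let $E'$ denote the linearization of \eqref{E} at
$\gb$. If $h$ is tangential, \eqref{Enormal} gives
\begin{equation}\label{I}
\begin{gathered}
2(E'h)_\tn=Ih+\cM h,\\
Ih=-h''+(n-1)r^{-1}h'+r^{-1}(\ga^{kl}h'_{kl})\ga .
\end{gathered}
\end{equation}
Here $\cM h$ is a combination of $rh'$ and $x$-derivatives of $h$ of order at
most $2$, and each coefficient is the sum of a smooth function and a function
in $H^2_b$. The solutions of $Ih=0$ are spanned by $1$ and $r^n$ in the
trace-free part, and by $1$ and $r^{2n}$ in the trace. Since $0<\nu-2<\nu<n$,
integration on $0<r<1$ gives two facts for $j\geq-1$. There is a bounded right
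inverse $I^{-1}:r^{\nu-2}H^j_b\to r^\nu H^{j+2}_b$. And
\begin{equation}\label{ode}
h\in r^{\nu-2}H^0_b,\quad Ih\in r^{\nu-2}H^j_b\quad\Longrightarrow\quad
h\in r^\nu H^{j+2}_b,
\end{equation}
with the corresponding estimate, because the constants are not in
$r^{\nu-2}H^0_b$.

\begin{proposition}\label{step}
There are $t_0$, $\ep$, $C_0$ and constants $A_t$, depending only on $n$, with
the following property. Given $(K_t)$ and $N\geq C_0$, there is $\la(N)$ such
that if $\la\geq\la(N)$, $g$ is admissible at frequency $\la$, and
$\err(g)\leq\la^{-N}$, then there is a tangential tensor $\Psi$ supported in
$\Pi$ with
$$
\|\Psi\|_{(t_0+t)}\leq A_t\la^{3t/2+C_0-N}\quad(t\geq0),\qquad
\err(g+\Psi)\leq\la^{C_0-2N}.
$$
\end{proposition}

It is essential that $\ep$ does not depend on $N$. This is what gives a
smooth solution on a fixed neighborhood.

\begin{proof}[Proof of Theorem~\ref{poincare} using Proposition~\ref{step}]
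Choose coordinates centered at $x_0$ in which the given metric has components
$\ga_*(x)$ with $\ga_*(0)=\eta$. Let $\ga=\eta+\chi(x)(\ga_*(\tau x)-\eta)$,
where $\chi$ is supported in $[-2,2]^n$ and equal to $1$ on $Q$. On $Q$, $\ga$
is isometric to a constant multiple of the given metric near $x_0$. After
rescaling $r$, it therefore suffices to solve $E(g)=0$ on $\Omega$ for one
small $\tau$. As $\tau\to0$ we have $\ga\to\eta$ in $C^\infty$, and so
$\err(g^\circ)\to0$.

Let $K_t$ be the sum of $A_t$ and a bound for $\|\ga-\eta\|_{C^{t_0+n+t}}$
valid for all small $\tau$. Let $N_0=2C_0+3$ and $\la_{k+1}=\la_k^{3/2}$, where
$\la_0\geq\la(N_0)$ is so large that $(1+A_0)\sum\la_k^{-1}\leq\ep/2$. Then
fix $\tau$ so small that $\|\ga-\eta\|_{C^{t_0+n}}\leq\ep/2$ and
$\err(g^\circ)\leq\la_0^{-N_0}$.

Start from $g_0=g^\circ$. Suppose $g_k$ is admissible at frequency
$\la_k\geq\la(N_k)$ and $\err(g_k)\leq\la_k^{-N_k}$, with $N_k\geq N_0$. Let
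$g_{k+1}=g_k+\Psi_k$ be given by Proposition~\ref{step}. The bounds
$\|\Psi_j\|_{(t_0+t)}\leq A_t\la_{j+1}^t\la_j^{-1}$ for $j\leq k$ show that
$g_{k+1}$ is admissible at frequency $\la_{k+1}$. Since $N_k\geq2C_0+3$, we
have $\err(g_{k+1})\leq\la_{k+1}^{-N_k-1}$. Put $N_{k+1}=N_k+1$ if
$\la_{k+1}\geq\la(N_k+1)$, and $N_{k+1}=N_k$ otherwise. The induction
continues, and $N_k\to\infty$. Hence $\psi=\sum\Psi_k$ converges in every norm
$\|\cdot\|_{(t)}$, and $g=g^\circ+\psi$ satisfies $E(g)=0$ on $\Omega$.

It remains to find the expansion. The equation $E_\tn=0$ has the form
$$
I\psi=-2E_\tn(g^\circ)
+r^2\Phi(r,x,r^{-1}\psi',r^{-2}\psi,r^{-2}\pa_x\psi,r^{-2}\pa_x^2\psi),
$$
where $\Phi$ is smooth and vanishes when $\psi=0$. Differentiating it shows
that $\psi$ is smooth for $r>0$ and that all of its derivatives by $r\pa_r$
and $\pa_x$ are $O(r^\nu)$. If the expansion of $\psi$ is known modulo
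$O(r^\beta)$, with $\beta>2$ not an integer, then so is that of the right
side. Integration then gives the expansion of $\psi$ modulo $O(r^{\beta+2})$.
Thus $\psi$ has a complete expansion in terms $r^j(\log r)^l$ with $j\geq n$.
It defines a formal solution of the Einstein equation in normal form, and all
of these are listed in \cite[Theorem 4.8]{FG}; see the end of
\cite[Chapter 3]{FG} for the completeness of the list.
\end{proof}

\section{Linear Theory}\label{linear}

For the rest of the paper, $g$ satisfies the hypotheses of
Proposition~\ref{step}, and
$$
\delta=\la^{-N},\qquad \La=\la^{5/4},\qquad s=4N+s_0,
$$
where $s_0$ is a large integer depending only on $n$. The constants $C$, and
those implicit in $\lesssim$, depend only on $n$. Constants $C_*$ may depend
also on $N$ and $(K_t)$, but not on $\la$. We take $t_0$ and $C_0$ large,
$\ep$ small, and finally $\la$ large. In particular we may assume that
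$C_*\La^{-1}\leq\ep$ and $\La^C\delta\leq\La^{-1}$.

Let $W$ and $J$ be the Fourier multipliers in $x$ with symbols
$\jb{\xi/\La}^{-s}$ and $\jb\xi^{-1}$. Let $H^t_\La$ be the Sobolev space with
weight $\jb{\xi/\La}^t$, and $H^t_\La(Q)$ the space of restrictions to $Q$.
Set
$$
|f|_t=\|J^{-t}Wf\|_{L^2(\{r\leq2\},\ r^{1-n}dr\,dx)} .
$$
We use the same notation for functions of $x$ alone, with the measure $dx$.
For a function $\al$ of $x$ supported in a fixed ball, put
$$
\al^W=W\al W^{-1}-\al,\qquad
[\al]=\sum_{|\beta|\leq2}\int\jb\xi^8\jb{\xi/\La}^{s+4}
|\pa^\beta\widehat\al|\,d\xi .
$$
We say that an operator $T$ on $\R^n$ has {\it order $m$ with bound $A$} if
$\jb xT\jb x:H^{t+m}\to H^t$ has norm $\lesssim A$ for $|t|\leq3$. Let $w_k$
be the multiplier with symbol $-i\pa_k\log W(\xi)$.

\begin{lemma}\label{comm}
The operator $\al^W$ has order $0$ with bound $C_*\La^{-1}[\al]$, and order
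$-1$ with bound $C_*[\al]$. The operator $\al^W-\sum(\pa_k\al)w_k$ has order
$-2$ with bound $C_*[\al]$.
\end{lemma}

\begin{proof}
After Fourier transformation, $\al^W$ has kernel
$\widehat\al(\xi-\zeta)\vartheta(\xi,\zeta)$, where
$\vartheta=W(\xi)/W(\zeta)-1$. We have
$|\pa^\beta\log W|\leq C_*(\La+|\xi|)^{-|\beta|}$ for $\beta\neq0$. By
Taylor's formula and Peetre's inequality,
$$
|\vartheta|\leq C_*\jb{\xi-\zeta}\jb{(\xi-\zeta)/\La}^{s+4}(\La+|\zeta|)^{-1}.
$$
The same holds for $\vartheta-(\xi-\zeta)\cdot\nabla\log W(\zeta)$ with the
factors $\jb{\xi-\zeta}$ and $(\La+|\zeta|)^{-1}$ squared. Both bounds persist
after one differentiation in $\xi$, in $\zeta$, or in both, and these
differentiations account for the weights $\jb x$. Now apply Schur's test.
\end{proof}

The case $\La=s=1$ gives the same statements for $\al^J=J\al J^{-1}-\al$, with
constants depending only on $n$.

By a {\it small coefficient} we mean a smooth function of $r$, of $g$, $g'/r$,
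$g''$, and of at most six of their $x$-derivatives, which vanishes when
$g=\eta$. Only finitely many occur below. Each is supported in $\Pi$, and its
norm in $H^{t_0-6+t}(\R^n)$ is $\lesssim\ep$ for $t=0$ and $\leq C_*\la^t$ for
all $t$, uniformly in $r$. Hence $[\al]\leq C_*$, and $\al^J$ has order $-1$
with bound $\ep$. By Lemma~\ref{comm}, multiplication by $\al$ has norm
$\lesssim\ep$ with respect to $|\cdot|_t$, $|t|\leq3$. Likewise a fixed cutoff
function has norm $\lesssim1$. The same bounds hold for $E$ and its first two
$x$-derivatives. They hold for $rE'_{ab}=r\pa_rE_{ab}$ in the sense of
$L^2(dr/r)$ instead of uniformly in $r$.

Let $E^\flat$ be the extension of $E|_\Omega$, supported in $\Pi$, given by a
fixed extension operator bounded on all the spaces $r^{\nu-2}H^1_b(H^t)$. Put
$E^\sharp=E-E^\flat$. For $t\geq4N$, the norm of $E^\flat$ in
$r^{\nu-2}H^1_b(H^t_\La)$ is at most $C_*(\delta+(\la/\La)^t)\leq C_*\delta$.
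Thus $E^\flat$ satisfies the multiplication bounds above with $\ep$ replaced
by $C_*\La^C\delta$. The tensor $E^\sharp$ satisfies them as stated, and it
vanishes on $\Omega$.

For a vector field $X$ put $DX=r^2\cL_X(r^{-2}\gb)$. Naturality gives
\begin{equation}\label{natural}
E'DX=\cL_XE .
\end{equation}
Write $X=r\sigma\pa_r+X^\top$, with $X^\top=X^i\pa_i$. Then $k=DX$ has
components
\begin{equation}\label{radial}
\begin{gathered}
k_{rr}=2r\sigma',\qquad k_{ri}=g_{ij}(X^j)'+r\pa_i\sigma,\\
k_{ij}=(\cL_{X^\top}g)_{ij}+\sigma(rg'-2g)_{ij}.
\end{gathered}
\end{equation}
The first two equations can be solved for $\sigma$ and then for $X^\top$ by
integration from $r=0$. By Hardy's inequality, $f\mapsto\int_0^rf\,dr/r$ maps
$r^{\nu-2}H^0_b$ to $r^{\nu-2}H^1_b$. So the solution satisfies
\begin{equation}\label{hardy}
|\sigma|_t+|r\sigma'|_t+|X^\top|_{t-1}+|(X^\top)'|_{t-1}\lesssim
|k_{rr}|_t+\sum|k_{ri}|_t .
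\end{equation}

Define
$$
[h,v]=\int\big(\jb{h,v}_\gb-\tfrac12\tr h\,\tr v\big)\,r^{1-n}\,dv_\gb .
$$
The form in the integrand is nondegenerate. Up to sign, $[E,v]$ is the first
variation of the Einstein--Hilbert action with cosmological term. By its
diffeomorphism invariance and the symmetry of its second variation,
\begin{equation}\label{symmetry}
[E,DX]=0,\qquad [E'h,v]-[h,E'v]=\int E*h*v\ r^{1-n}dr\,dx
\end{equation}
for $X$ and $v$ compactly supported in $\{r>0\}$. Here $*$ denotes
contractions with coefficients depending smoothly on $g$.

Fix $\theta\in C_c^\infty(0,1)$ with $\int\theta=1$. Let $\cV$ be the space of
symmetric tensors $v_0$, compactly supported in $\Omega$, whose
$x$-derivatives of all orders are $H^2$ in $r$, and which satisfy
\begin{equation}\label{V}
(v_0)_{rr}=2r\theta(r)c(x),\qquad (v_0)_{ri}=\theta(r)g_{ij}c^j(x)
\end{equation}
for some $c,c^j\in C_c^\infty(Q)$. The main estimate is the following.

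\begin{proposition}\label{apriori}
For $v_0\in\cV$,
$$
|v_0|_{-2}\leq C_*\big(|E'v_0|_0+\La^C\delta\,|v_0|_0\big).
$$
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{step} using Proposition~\ref{apriori}]
We say that a tensor on $\Omega$ has {\it size $A$} in a space of functions of
$r$ if its norm in that space, with values in $H^{s-C}_\La(Q)$, is at most
$C_*\La^CA$. Differentiation in $x$ and multiplication by the coefficients
which occur preserve size. They are used only a bounded number of times.

We first find a weak approximate solution. For $v_0\in\cV$ we have
$|[E,v_0]|=|[E^\flat,v_0]|\leq C_*\La^C\delta|v_0|_{-2}$. By
Proposition~\ref{apriori} and the Hahn--Banach theorem there are $h_1$ of size
$\delta$ and $e_1$ of size $\delta^2$ in $r^{\nu-2}H^0_b$ with
$$
-[E,v_0]=[h_1,E'v_0]+[e_1,v_0]\qquad(v_0\in\cV).
$$
Any $v\in C_c^\infty(\Omega)$ can be written $v=v_0+DX$, with $v_0\in\cV$ and
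$X$ compactly supported in $\Omega$. To see this, integrate the first two
equations of \eqref{radial} with $k=v-v_0$, choosing $c$ and then $c^j$ so
that $\sigma$ and $X^\top$ vanish near $r=1$. By \eqref{hardy},
$|v_0|_0\lesssim|v|_2$ and $|\cL_XE|_0\leq C_*\La^C\delta|v|_2$. Equations
\eqref{natural} and \eqref{symmetry} give
$$
[E'h_1+E,v]=[h_1,\cL_XE]-[e_1,v_0]+\int E*h_1*v\ r^{1-n}dr\,dx .
$$
Therefore the distribution $E'h_1+E$ has size $\delta^2$ in $r^{\nu-2}H^0_b$.

Next we restore the normal form. Integrate \eqref{radial} from $r=0$ to find
a new $X$ such that $h_2=h_1-DX$ is tangential. Then $h_2$ has size $\delta$
in $r^{\nu-2}H^0_b$. By \eqref{natural} and \eqref{hardy}, $e_2=E'h_2+E$ has
size $\delta^2$ there. Now \eqref{I} gives $Ih_2=2(e_2-E)_\tn-\cM h_2$.
Applying \eqref{ode} with $j=-1$ and then with $j=0$ shows that $h_2$ has size
$\delta$ in $r^\nu H^2_b$.

Put $h_3=2I^{-1}(e_2)_\tn$, which has size $\delta^2$ in $r^\nu H^2_b$, and
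let $h=h_2-h_3$. Then $2(E'h+E)_\tn=-\cM h_3$. Thus
\begin{equation}\label{residual}
\begin{split}
E'h+E\ &\text{ has size $\delta^2$ in } r^{\nu-2}H^0_b,\\
(E'h+E)_\tn\ &\text{ has size $\delta^2$ in } r^{\nu-2}H^1_b .
\end{split}
\end{equation}
By \eqref{ode} with $j=1$, $h$ has size $\delta$ in $r^\nu H^3_b$.

Extend $h$ to $(0,2)\times\R^n$ with comparable norm, vanishing near $r=2$.
Remove the frequencies $|\xi|>\la^{3/2}$, multiply by the cutoff $\chi(x)$ of
Section~\ref{iteration}, and call the result $\Psi$. The bounds on
$\|\Psi\|_{(t_0+t)}$ follow, once $C_*$ is absorbed in a power of $\la$. On
$\Omega$, the norm of $\Psi-h$ in $r^\nu H^3_b(H^4(Q))$ is at most
$C_*\La^C\la^{-(s-C)/4}\delta$. This is at most $C_*\La^C\delta^2$ if $s_0$ is
large. By \eqref{Enormal}, $E(g+\Psi)-E(g)-E'\Psi$ has norm
$\lesssim\|\Psi\|_{(t_0)}^2$ in $r^{\nu-2}H^1_b(H^1(Q))$.

Hence $E(g+\Psi)$ satisfies the two bounds \eqref{residual}, with values in
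$H^1(Q)$. Finally, \eqref{bianchi} for $g+\Psi$ expresses
$r\pa_r\widehat E_{ri}$ and $r\pa_r\widehat E_{rr}$ in terms of $E$ and
$r\pa_xE$, with bounded coefficients. This supplies the missing
$r$-derivative of the other components. We conclude that
$\err(g+\Psi)\leq C_*\la^C\delta^2\leq\la^{C_0-2N}$.
\end{proof}

\section{Separation of Components}\label{gauge}

For $j=0,1,2$, a function $\phi(r,x)$ is said to be of {\it type $j$} when we
write $\phi=r^{n-j}U$ and regard $U$ as a function of
$z=(y,x)\in\R^{n+2-2j}\times\R^n$ which is radial in $y$, with $r=|y|$. The
norm
$$
\|\phi\|^2=\int\phi^2\,r^{1-n}dr\,dx
$$
is then a multiple of the $L^2$ norm of $U$, and we denote this space by
$L^2$. We define $\nabla\phi$, the Sobolev spaces $\cH^k$, and their
homogeneous versions $\dH^k$ by means of $U$. Thus the radial component of
$\nabla\phi$ is $\phi'-(n-j)\phi/r$. We call $\phi$ a {\it test function} if
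$U\in C_c^\infty$. The inequalities of Hardy and Rellich give
\begin{equation}\label{HR}
\begin{gathered}
\|\jb z^{-1}\phi\|\lesssim\|\nabla\phi\|\quad(j\leq2),\\
\|\phi/r\|\lesssim\|\nabla\phi\|,\qquad
\|\jb z^{-2}\phi\|\lesssim\|\nabla^2\phi\|\quad(j\leq1).
\end{gathered}
\end{equation}
Dually, $\|\phi\|_{\dH^{-1}}\lesssim\|\jb z\phi\|$.

For $j=0,1$ put
$$
a_j=\pa_r-j/r,\qquad b_j=-a_j^*=\pa_r-(n-1-j)/r .
$$
The operator $a_j$ takes type $j$ to type $j+1$, and $b_j$ takes it back. The
Laplacian in $y$ on the three types is $L=b_0a_0$, $L=a_0b_0=b_1a_1$, and
$L=a_1b_1$. Explicitly,
\begin{equation}\label{L}
L=\pa_r^2-\frac{n-1}r\pa_r+\frac{j(n-j)}{r^2}.
\end{equation}
The Hankel transform of order $n/2-j$ turns $a_j$, $b_j$ and $L$ into
multiplication by $\mu$, $-\mu$ and $-\mu^2$.

Use the frame $\pa_r$, $e_i=(\eta^{-1}g)^{-1/2}\pa_i$, in which $g$ has
components $\eta_{ij}$. Represent a vector field by its components
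$(X_i,X_r)$, of types $(0,1)$. Represent a symmetric tensor by
$$
(\phi_{ij},\,h_{ri},\,h_{rr})\ \text{ of types }(0,1,2),\qquad
\phi_{ij}=h_{ij}+\tfrac1{n-2}h_{rr}\eta_{ij}.
$$
Norms, inner products $\jb{\cdot,\cdot}$ and adjoints are formed by summing
over these components, so they are positive definite. Define
\begin{gather*}
P=L+\pa_ig^{ij}\pa_j,\\
D_1X=\Big(e_iX_j+e_jX_i+\tfrac2{n-2}\eta_{ij}b_0X_r,\ \ a_0X_i+e_iX_r,\ \
2a_1X_r\Big),\\
Bh=\dv h-\tfrac12d\tr h-(n-1)r^{-1}h(\pa_r,\cdot).
\end{gather*}
The operator $P$ acts on each component separately, and $B$ is formed with
respect to $\gb$. In the frame,
\begin{align*}
DX&\equiv D_1X,\\
(Bh)_i&\equiv\eta^{jk}e_j\phi_{ik}-\tfrac12e_i\tr\phi+b_0h_{ri},\\
(Bh)_r&\equiv\eta^{jk}e_jh_{rk}-\tfrac12a_0\tr\phi+\tfrac{n-1}{n-2}b_1h_{rr},
\end{align*}
modulo connection terms of order zero with small coefficients. Each of these
terms either preserves type or has a coefficient linear in $g'=O(r)$. It
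follows that $D:\cH^{k+1}\to\cH^k$ is bounded for $|k|\leq1$, and that
$B:\cH^{k+1}\to\cH^k$ is bounded for $k=0,1$. Moreover $D$ takes test fields
to $\cH^2$. Indeed, the terms of $D$ which change type act on $U$ with a
factor $g'/r$ into type $0$, or with a factor $rg'$ into type $1$. These
factors are locally $H^2$ in $y$ since $\psi\in r^\nu H^3_b$.

\begin{lemma}\label{decouple}
We have
\begin{equation}\label{sep}
2E'h=-Ph+DBh+Rh,
\end{equation}
where $R$ is a combination of $\pa_x$, $r\pa_r$ and $1$ with small
coefficients, and the coefficients of $r\pa_r$ depend only on $g$ and $g'/r$.
With $E'$ defined on $\cH^1$ by \eqref{sep}, the identity \eqref{natural}
holds in $\cH^{-1}$ for $X\in\dH^1\cap\dH^2$.
\end{lemma}

\begin{proof}
Let $\beta=\dv h-\frac12d\tr h$, let $\Delta_L$ be the Lichnerowicz Laplacian,
and let $a,b$ run over all directions. Since
$\nabla^2r=\frac12g'=O(r)$, linearizing \eqref{E} gives
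\begin{align*}
2(E'h)_{ab}\equiv{}&\Delta_Lh_{ab}+\nabla_a\beta_b+\nabla_b\beta_a
-2r^{-1}\beta_r\gb_{ab}+2nr^{-2}h_{rr}\gb_{ab}\\
&-(n-1)r^{-1}(\nabla_ah_{br}+\nabla_bh_{ar}-\nabla_rh_{ab})
\end{align*}
modulo small coefficients times $h$. Now
$(DY)_{ab}=\nabla_aY_b+\nabla_bY_a-2r^{-1}Y_r\gb_{ab}$. Taking $Y=Bh$ and
subtracting, we obtain
\begin{align*}
(2E'h-DBh)_{ab}\equiv{}&-\nabla^c\nabla_ch_{ab}+(n-1)r^{-1}\nabla_rh_{ab}
+2r^{-2}h_{rr}\gb_{ab}\\
&-(n-1)r^{-2}(h_{br}\nabla_ar+h_{ar}\nabla_br).
\end{align*}
In the frame, the connection terms contribute only to $R$, because those which
accompany $\pa_r$ or $r^{-1}$ are $O(r)$. The potentials multiplying $h_{ri}$
and $h_{rr}$ are $-(n-1)r^{-2}$ and $-2(n-2)r^{-2}$, as required by \eqref{L}.
The term $2r^{-2}h_{rr}\eta_{ij}$ in the tangential component cancels on
passing to $\phi_{ij}$. This proves \eqref{sep}.

If $X$ is a test field, then $DX\in\cH^2$ and $BDX\in\cH^1$. So both sides of
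\eqref{natural} lie in $L^2$, and they agree almost everywhere. Both are
continuous from $\dH^1\cap\dH^2$ to $\cH^{-1}$. For $\cL_XE$ this follows from
\eqref{HR}, which places $\sigma=X_r/r$ in $r^{\nu-2}H^1_b(L^2)$ and shows
that in fact $\cL_XE\in L^2$.
\end{proof}

\begin{lemma}\label{elliptic}
The operators $D_1^*D$ and $D_1^*D_1$ are isomorphisms $\dH^k\to\dH^{k-2}$ for
$k=1,2$, and $D_1^*D_1$ is one for $k=0$. The inverses have norm $\lesssim1$
and agree on their common domains.
\end{lemma}

\begin{proof}
Let $D_0$ be the operator $D_1$ for $g=\eta$. Under the Hankel and Fourier
transforms it becomes
$$
X\mapsto\Big(i\xi_iX_j+i\xi_jX_i-\tfrac{2}{n-2}\mu\eta_{ij}X_r,\ \
\mu X_i+i\xi_iX_r,\ \ 2\mu X_r\Big).
$$
This is homogeneous of degree $1$ and injective for $(\mu,\xi)\neq0$. So
$D_0^*D_0$ is an isomorphism for every $k$. By \eqref{HR}, the operators in
question differ from it by $O(\ep)$ in norm for $k=1,2$. The case $k=0$ is
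dual to $k=2$. The inverses are given by the same Neumann series.
\end{proof}

Since $L$ commutes with $a_j$ and $b_j$, the operator $PD_1-D_1P$ has order
two. It is a combination, with small coefficients, of $\pa_x^2$,
$r\pa_r\pa_x$ and $\pa_x$. In particular
\begin{equation}\label{PD}
\|\jb z(PD_1-D_1P)X\|\lesssim\ep\|\nabla^2X\| .
\end{equation}

Let $\om\geq1$ be a smooth nondecreasing function of $|z|^2/2$ which is
constant for large $|z|$, and let $\dot\om$ be its derivative. Define
$$
V_0=r\pa_r+\sum g^{ij}x^j\pa_i,\qquad V=\om V_0,\qquad Z=2V+\dv V,
$$
acting on $U$, with the Euclidean divergence in $z$. The operator $Z$ is
skew-adjoint in $L^2$, so it is given by the same formula on functions $\phi$
of all three types. Put $\|H\|_*=\|H\|+\|\jb z\nabla H\|$.

\begin{lemma}\label{multiplier}
Let $u\in\cH^2$ be a symmetric tensor and $Y\in\cH^1$ a vector field with
$$
Pu=D_1Y+G,\qquad D_1^*u=H,
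$$
where $\|\jb zG\|$ and $\|H\|_*$ are finite. Then
\begin{equation}\label{Y}
\|Y\|\lesssim\|G\|_{\dH^{-1}}+\|H\|+\ep\|\jb z^{-1}u\|,
\end{equation}
\begin{equation}\label{morawetz}
\begin{split}
\|\om^{1/2}\nabla u\|^2+\|\dot\om^{1/2}V_0u\|^2\lesssim{}&|\jb{G,Zu}|
+C_\om\|Y\|\big(\|\nabla u\|+\|H\|_*\big)\\
&+C'_\om\|\jb z^{-1}u\|\,\|\nabla u\| .
\end{split}
\end{equation}
The constants $C_\om$, $C'_\om$ depend only on $n$ and $\om$. For $\om=1$ one
can take $C'_\om=\ep$.
\end{lemma}

\begin{proof}
Solve $D_1^*D_1X=Y$ with $\|\nabla^2X\|\lesssim\|Y\|$. Approximating $X$ by
test fields, we obtain
\begin{align*}
\|Y\|^2&=\jb{Pu-G,D_1X}\\
&=\jb{H,PX}+\jb{u,(PD_1-D_1P)X}-\jb{G,D_1X}.
\end{align*}
Together with \eqref{PD}, this gives \eqref{Y}.

Write $P=\pa_a\mathsf g^{ab}\pa_b$ in the variables $z$, so that
$V_0=\sum\mathsf g^{ab}z^b\pa_a$. For each component $U$, integration by parts
gives
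$$
-\jb{PU,ZU}=\int2\mathsf g^{ab}\pa_aV^c\,U_bU_c-(V\mathsf g^{ab})U_aU_b
+U\mathsf g^{ab}U_b\,\pa_a\dv V .
$$
The sum of the first two terms in the integrand is
$$
2\dot\om(V_0U)^2+\om\big(2|\nabla U|^2+O(\ep)|\nabla U|^2\big).
$$
It is positive in every signature because $\eta^2$ is the identity matrix. The
function $\nabla\dv V$ is bounded and compactly supported, and it is $O(\ep)$
if $\om=1$. This accounts for the last term of \eqref{morawetz}.

For the term containing $Y$, write
$$
\jb{D_1Y,Zu}=\jb{Y,(D_1^*Z-ZD_1^*)u+ZH}.
$$
We have $[\pa_r-c/r,\,r\pa_r]=\pa_r-c/r$ for every constant $c$. So the
commutator of $Z$ with $a_j$ or $b_j$ is a bounded multiple of the same
operator, plus terms with no singularity at $r=0$. With \eqref{HR} this gives
$\|(D_1^*Z-ZD_1^*)u\|\leq C_\om\|\nabla u\|$. Also
$\|ZH\|\leq C_\om\|H\|_*$.

To justify these integrations, multiply $V$ by a cutoff at $|z|\sim R_0$. The
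bounds are uniform in $R_0$, and by \eqref{HR} the additional terms tend to
zero as $R_0\to\infty$.
\end{proof}

\section{The A Priori Estimate}\label{estimate}

In this section we prove Proposition~\ref{apriori}. Let $v_0\in\cV$. By
Lemma~\ref{elliptic} there is $X\in\dH^1\cap\dH^2$ such that
$$
v=v_0-DX\in\cH^1\quad\text{satisfies}\quad D_1^*v=0 .
$$
Differentiating this equation shows that all $x$-derivatives of $v$ are also
in $\cH^1$. With $Y_0=Bv\in L^2$, Lemma~\ref{decouple} gives
\begin{equation}\label{v}
\begin{gathered}
Pv=D_1Y_0+G_0,\\
G_0=Rv+(D-D_1)Y_0+2\cL_XE-2E'v_0 .
\end{gathered}
\end{equation}
The tensor $G_0$ is in $L^2$ and is supported in $\Pi$. Since $D_1^*v=0$, we
have $D_1^*Pv=(PD_1-D_1P)^*v$, which is in $L^2$ and is supported in $\Pi$.
So $D_1^*D_1Y_0\in\dH^{-1}$, and $Y_0\in\cH^1$ by Lemma~\ref{elliptic}. Then
\eqref{v} gives $Lv\in L^2$, so $v\in\cH^2$.

Put $u=Wv$ and $Y=WY_0$, and set
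\begin{gather*}
S=\|\nabla u\|,\qquad S_1=\|\nabla Ju\|\leq S,\\
F=|E'v_0|_0+\La^C\delta|v_0|_0,\qquad T=F+\La^{-1}S .
\end{gather*}
The symbol of $J^{-1}-1$ is at most $|\xi|$, so \eqref{HR} gives
$\|\jb z^{-1}u\|\lesssim S_1$. Let $\chi_1(x)$ be a cutoff equal to $1$ near
$[-2,2]^n$. By Lemma~\ref{comm},
\begin{equation}\label{local}
|\chi_1v|_0+|\nabla(\chi_1v)|_{-1}\lesssim S_1,\qquad|\chi_1v|_1\lesssim S .
\end{equation}

The field $X$ is not supported in $\Omega$, and $E$ is only $O(\ep)$ outside
$\Omega$. The next lemma controls the resulting term in \eqref{v}, and it
recovers $v_0$ from $v$.

\begin{lemma}\label{recover}
We have $|v_0|_{-2}\lesssim S_1$ and $|\cL_XE|_0\lesssim\ep S_1+C_*T$.
\end{lemma}

\begin{proof}
Apply \eqref{radial} to $k=v_0-v$. By \eqref{HR}, $\sigma$ and $X^\top$ are in
$L^2$ on bounded sets. They are therefore obtained by integration from $r=0$.
In these integrals we replace $v$ by $\chi_1v$, which does not change $X$
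near $\Pi$. Put $\Theta=\int_0^r\theta$. Then \eqref{V} gives
$$
\sigma=\Theta c+\widehat\sigma,\qquad
X^j=\Theta c^j-\Big(\int_0^rr\,\Theta g^{jk}\,dr\Big)\pa_kc+\widehat X^j,
$$
where $\widehat\sigma$ and $\widehat X$ satisfy \eqref{hardy} with right side
$|\chi_1v|_t$.

For $1<r<2$ we have $v_0=0$. Let $c_i=\eta_{ij}c^j$ and
$\varpi(r)=\int_0^rr\,\Theta\,dr$, and let $t$ be $0$ or $1$. Multiply the last
equation of \eqref{radial} by a cutoff equal to $1$ on $Q$. It shows that on
$1<r<2$ the tensor
$$
\pa_ic_j+\pa_jc_i-2c\,\eta_{ij}-2\varpi(r)\pa_i\pa_jc
$$
has $|\cdot|_{t-2}$ norm $\lesssim|\chi_1v|_t+\ep(|c|_t+\sum|c_j|_{t-1})$.
Since $\varpi$ is not constant on $(1,2)$, the same bound holds separately for
$\pa_i\pa_jc$ and for $\pa_ic_j+\pa_jc_i-2c\,\eta_{ij}$.

Because $c$ and $c_j$ are supported in $Q$, we have
$$
|c|_t\lesssim\sum|\pa_i\pa_jc|_{t-2},\qquad
\sum|c_j|_{t-1}\lesssim\sum|\pa_ic_j+\pa_jc_i|_{t-2}.
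$$
At frequencies $|\xi|\geq1$ this is clear from the symbols. For $|\xi|\leq1$,
write $\widehat c(\xi)$ and $\widehat c_j(\xi)$ as the pairings of $\pa_1^2c$
and $\pa_jc_j$ with cut-off antiderivatives of $e^{-ix\cdot\xi}$. The latter
have dual norm $\lesssim1$ when $\La$ is large. Absorbing the terms containing
$\ep$, we obtain $|c|_t+\sum|c_j|_{t-1}\lesssim|\chi_1v|_t$. Hence
\begin{equation}\label{Xbound}
|\sigma|_t+|r\sigma'|_t+|X^\top|_{t-1}+|(X^\top)'|_{t-1}\lesssim|\chi_1v|_t
\qquad(t=0,1).
\end{equation}
The first assertion follows from $v_0=v+DX$ and \eqref{local}.

The tensor $\cL_XE$ is the sum of $\sigma r\pa_rE$, $X^i\pa_iE$, and products
of $E$ with first derivatives of $X$. Since
$r^{\nu-2}H^1_b\cdot H^0_b\subset r^{\nu-2}H^0_b$, \eqref{Xbound} gives
$|\sigma r\pa_rE|_0\lesssim\ep S_1$. Also $|E(r\sigma)'|_0\lesssim\ep S_1$.
For the other terms we treat $E^\sharp$ and $E^\flat$ separately. We use
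Korn's inequality in $x$: for a tangential field $\Xi$,
\begin{equation}\label{korn}
|\Xi|_{t+1}\lesssim|\cL_\Xi g|_t+|\Xi|_t\qquad(t=-1,0).
\end{equation}
This follows from the Fourier transform when $g=\eta$, and in general by
absorbing a term $\ep|\Xi|_{t+1}$.

Let $\al$ be a component of $E^\sharp$ or of $\pa_xE^\sharp$. It vanishes on
$\Omega$, so $\al k=-\al v$ and $\al\nabla k=-\al\nabla v$. Apply \eqref{korn}
with $t=-1$ to $\al X^\top$, and use the last equation of \eqref{radial}. The
result is
$$
|\al X^\top|_0\lesssim\ep\big(|\chi_1v|_{-1}+|\sigma|_{-1}+|X^\top|_{-1}\big)
\lesssim\ep S_1 .
$$
Now let $\al$ be a component of $E^\sharp$. The bound just proved applies to
$\al$ and to $\pa_x\al$. So \eqref{korn} with $t=0$ gives
$|\al X^\top|_1\lesssim\ep S_1$, and hence
$|\al\pa_xX^\top|_0\lesssim\ep S_1$.

Differentiating the last equation of \eqref{radial} in $r$ gives
$$
\cL_{(X^\top)'}g=\big(k_\tn'+r^{-1}k_{rr}g\big)-\tfrac12k_{rr}g'
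-\cL_{X^\top}g'-\sigma(rg''-g').
$$
In terms of the components of Section~\ref{gauge}, the expression in
parentheses is $a_0\phi-\frac1{n-2}(b_1k_{rr})\eta$, up to small coefficients
times $k$. It is therefore controlled by $\nabla k$ and $k$. Apply
\eqref{korn} with $t=-1$ to $\al(X^\top)'$. By \eqref{local}, \eqref{Xbound}
and the bound for $\al X^\top$, we get $|\al(X^\top)'|_0\lesssim\ep S_1$. The
second equation of \eqref{radial} then gives
$|\al r\pa_x\sigma|_0\lesssim\ep S_1$. This disposes of $E^\sharp$.

For $E^\flat$, multiplication has norm at most $C_*\La^C\delta$. By
\eqref{Xbound} with $t=1$, the terms containing $X^\top$, $(X^\top)'$ and
$\pa_x\sigma$ are at most $C_*\La^C\delta S$. By \eqref{korn} with $t=0$ and
\eqref{radial}, the term containing $\pa_xX^\top$ is at most
$C_*\La^C\delta(|v_0|_0+S)$. Both bounds are at most $C_*T$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{apriori}]
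We have $D_1=D_0+\sum\al\pa_x$, with small coefficients $\al$ which preserve
type. Conjugating \eqref{v} by $W$ gives $Pu=D_1Y+G$ and $D_1^*u=H$, where,
with sums understood,
\begin{equation}\label{GH}
\begin{split}
G={}&WRv+W(D-D_1)Y_0-\pa_i(g^{ij}-\eta^{ij})^W\pa_ju\\
&+\al^W\pa_xY+G_2,\\
H={}&\pa_x\al^Wu,\qquad G_2=2W(\cL_XE-E'v_0).
\end{split}
\end{equation}
Lemmas~\ref{comm} and \ref{recover} give
$$
\|\jb zG_2\|\lesssim\ep S_1+C_*T,\qquad\|H\|\leq C_*S_1,\qquad
\|H\|_*\leq C_*S .
$$

We first estimate $Y$. In $Rv$ and $\al^W\pa_xY$, move the derivatives to the
left of the coefficients. Lemma~\ref{comm} then shows that
$\|G\|_{\dH^{-1}}\lesssim\ep\|Y\|+C_*(S_1+T)$. By \eqref{Y},
\begin{equation}\label{Ybound}
\|Y\|\leq C_*(S_1+T).
\end{equation}

Next we bound $S$ in terms of $S_1$. Put
$A=-(\pa_kg^{ij})w_k\pa_i\pa_j$. By Lemma~\ref{comm} and \eqref{Ybound},
$$
G=(R+A)u+G_1,\qquad\|\jb zG_1\|\leq C_*(S_1+T).
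$$
The operator $A$ has order one, and it need not be small when $s$ is large.
To absorb it, choose $\om$ with $\dot\om=\kappa\om$ on $\Pi$, where $\kappa$
is to be determined. The symbols of the operators $w_k\pa_i$ are bounded in
the class $S^0$, uniformly in $\La$. Their commutators with $\om^{1/2}$
therefore have order $-1$ in $x$. Hence
$$
\|\om^{1/2}(R+A)u\|\leq C_*\|\om^{1/2}\nabla u\|+C_{*,\om}S_1,
$$
where the first constant does not depend on $\om$. Since $(R+A)u$ is supported
in $\Pi$,
\begin{align*}
|\jb{(R+A)u,Zu}|\leq{}&2\kappa^{-1/2}\|\om^{1/2}(R+A)u\|\,
\|\dot\om^{1/2}V_0u\|\\
&+C_{*,\om}SS_1 .
\end{align*}
Fix $\kappa$, depending only on $C_*$, so large that the leading part of this
is absorbed by the left side of \eqref{morawetz}. The remaining terms in
\eqref{morawetz} are at most $C_*(S_1+T)S$. For $\La$ large we obtain
\begin{equation}\label{high}
S\leq C_*(S_1+F).
\end{equation}

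Finally we bound $S_1$. Conjugating once more, by $J$, gives
$$
PJu=D_1JY+\widetilde G,\qquad D_1^*Ju=\widetilde H,
$$
where
$$
\widetilde G=JG-\pa_i(g^{ij}-\eta^{ij})^J\pa_jJu+\al^J\pa_xJY,\qquad
\widetilde H=JH+\pa_x\al^JJu .
$$
The operators $\al^J$ have order $-1$ with bound $\ep$. In $JG$ and $JH$, the
factor $J$ cancels one $x$-derivative. We can therefore use the first bound of
Lemma~\ref{comm}, which has the factor $\La^{-1}$, for all the operators
$\al^W$ arising in \eqref{GH}. With \eqref{Ybound}, this gives
$$
\|\jb z\widetilde G\|\lesssim\ep(S_1+\|JY\|)+C_*T,\qquad
\|\widetilde H\|_*\lesssim\ep S_1+C_*T .
$$
The constants multiplying $\ep$ here depend only on $n$. From \eqref{Y} we get
$\|JY\|\lesssim\ep S_1+C_*T$. Then \eqref{morawetz} with $\om=1$ gives
$$
S_1^2\lesssim(\ep S_1+C_*T)(S_1+C_*T).
$$
So if $\ep$ is small, depending only on $n$,
\begin{equation}\label{low}
S_1\leq C_*(F+\La^{-1}S).
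\end{equation}
For $\La$ large, \eqref{high} and \eqref{low} imply $S\leq C_*F$. By
Lemma~\ref{recover}, $|v_0|_{-2}\leq C_*F$.
\end{proof}

This completes the proof of Proposition~\ref{step}, and with it the proofs of
Theorems~\ref{poincare} and \ref{main}.

\end{document}
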